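\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ssm}{ssm}

\title{Thom--Mather transversality in algebraic cobordism}
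\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A morphism of complex projective manifolds can be rigid, so Thom's transversality theorem and Mather's density theorem for stable maps both fail in algebraic geometry. We show that both hold up to algebraic cobordism, for every target and with integer coefficients. The Transversality Theorem writes any cobordism class as a difference of two maps that are jointly transverse to prescribed submanifolds of multijet spaces. The Stability Theorem says that locally stable maps from $m$-folds generate the $m$-th cobordism group of a projective $n$-fold if and only if $(m,n)$ lies in Mather's nice dimensions. As an application, in the nice dimensions every algebraic cycle is rationally equivalent to one whose singularities belong to Mather's finite list. This carries the smoothing theorem of Koll\'ar and Voisin past the middle dimension.
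\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generic maps}
The universal formulas of global singularity theory describe the singularity loci of a map $f:M^m\to N^n$ when $f$ is {\em generic}. This applies to the classical Thom polynomials, to Kazarian's multisingularity formulas \cite{Ka}, and to the SSM-Thom polynomials of Koncki and Rim\'anyi \cite{KR}, which concern locally stable maps.

In differential topology the hypothesis costs little. By Thom's theorem, in Mather's multijet form, a small perturbation makes any map transverse to given conditions on its jets. By Mather's theorem \cite{M5,M6}, stable maps are dense exactly when $(m,n)$ lies in the {\em nice dimensions}.

In algebraic geometry there may be nothing to perturb. Let $N$ be the blow-up of the plane at ten smooth points of a cuspidal cubic. The strict transform of the cubic has negative self-intersection, so it is the only effective cycle in its homology class, and no deformation of its parametrization removes the cusp. The known transversality theorems need a target with many motions: a projective or affine space \cite{Mgp,FJR}, a homogeneous variety \cite{Kl2}, or a flexible variety \cite{Ku}. The choice of a suitable class of maps is a recognized difficulty of the subject \cite[Sect.~3]{KR}. Ohmoto \cite{Oh} works around it by defining multisingularity classes for arbitrary maps through Hilbert schemes.

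\subsection{Transversality up to cobordism}
The Landweber--Novikov classes, which enter the target formulas, depend only on the class $[f]$ in the algebraic cobordism group $\Omega_m(N)$ of Levine and Morel \cite{LM}. So does the cycle class $f_*[M]$. It is therefore natural to ask whether generic maps are plentiful {\em up to cobordism}.

Our first main result, the {\em Transversality Theorem}~\ref{thm:T}, says that they are, with no assumption on $N$ or on the dimensions. Given finitely many conditions on multijets, every class in $\Omega_m(N)$ equals $[f_+]-[f_-]$, where the disjoint union $f_+\sqcup f_-$ is transverse to all the conditions. The proof is constructive. To every $f$ it attaches transverse maps $f_1,\ldots,f_d$ with
\begin{equation}\label{eq:main}
\boxed{\ [f]=\sum_{t=1}^{d}(-1)^{t-1}\binom dt\,[f_t]\ \in\Omega_m(N),\qquad d=(m+1)(n+2).\ }
\end{equation}
The cuspidal curve above shows that negative coefficients cannot be avoided.

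\subsection{The nice dimensions}
Our second main result, the {\em Stability Theorem}~\ref{thm:S}, is the algebraic counterpart of Mather's theorem. For every projective manifold $N$ of dimension $n$,
\[
\text{locally stable maps generate }\Omega_m(N)
\quad\Longleftrightarrow\quad
(m,n)\text{ is nice}.
\]
Outside the nice dimensions they do not generate even over $\QQ$.

This determines when stability restricts the characteristic classes of a map. Koncki and Rim\'anyi suggest that the denominators of their Master Series may lead to new arithmetic constraints on these classes \cite[Rem.~1.1]{KR}. In the nice dimensions, every identity or congruence among the Landweber--Novikov classes of stable maps holds for all maps. In every other pair of dimensions, stable maps satisfy an identity that some map violates (Theorem~\ref{thm:constraints}).

\subsection{Singularities of algebraic cycles}
Borel and Haefliger \cite{BH} asked whether every algebraic cycle is equivalent to a combination of smooth subvarieties. After the work of Hironaka \cite{Hi} and Kleiman \cite{Kl1}, Koll\'ar and Voisin \cite{KV} proved this for $2m<n$. For $2m=n$ their method gives immersions. Huang \cite{Hu} extended the result for $2m<n$ to algebraic cobordism. When $2m\ge n$, singularities are in general unavoidable \cite{HRT}, \cite[Thm.~0.3]{Be}, and the question becomes {\em which} singularities are needed.

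Theorem~\ref{thm:cycles} shows that those of a generic map suffice. For every $m<n$, the Chow group $\CH_m(N)$ is generated by subvarieties with smooth normalization and with singular locus of dimension at most $2m-n$. In the nice dimensions, which include the range $7m\le 6n+7$, only Mather's finitely many local models occur. The case $2m<n$ is the theorem of Koll\'ar and Voisin, which our proof does not use.

Over $\RR$ the method also gives an approximation theorem in which no differences appear (Theorem~\ref{thm:real}).

\subsection{The construction}
We factor $f$ as $M\hookrightarrow Y\to N$, where $Y\to N$ is a submersion outside a subset of {\em arbitrarily large codimension}, and the class of $M$ in $Y$ is the top Chern class of a vector bundle $V$. The manifold $Y$ is obtained by blowing up a graph repeatedly; each step raises the codimension of the critical locus by one. The maps $f_t$ are defined on the zero loci of general sections of positive twists of $V$. These loci miss the critical locus, so their jets in $N$ move freely.

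The blow-up of a graph is used in \cite[Prop.~3.7]{KV} to obtain a flat morphism from a finite map of codimension one. Shrinking a bad locus by one dimension at a time goes back to Chow's moving lemma and to \cite{Hi}. The iteration is also suggested by the principle that convolution improves the singularities of morphisms \cite{GH}. The remaining tools are Thom's parametric argument, Mather's stability criterion and, for the converse in the Stability Theorem, the positivity theorem of Fulton and Lazarsfeld.

\subsection{Conventions}
We work over $\C$, except in Section~\ref{s:real}. A {\em manifold} is a smooth quasi-projective variety of pure dimension, not necessarily connected. A {\em map} $f:M\to N$ is a projective morphism of manifolds. The target $N$ is nonempty of dimension $n\ge1$, the source $M$ has dimension $m$, and $l=n-m$. Germs are holomorphic. For a morphism $p$ we write $\Crit(p)$ for the set of points where $p$ is not a submersion. The empty set has infinite codimension.

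\section{Singularities}\label{s:sing}
This section recalls standard material; see \cite{M4,M5,MNB}.

\subsection{Conditions on multijets}
Fix $m$, and let $k,r\ge1$. For a manifold $X$ let $J^k(X)$ be the manifold of $k$-jets of germs $(\C^m,0)\to X$, that is, of morphisms
\[
\operatorname{Spec}\C[x_1,\ldots,x_m]/(x_1,\ldots,x_m)^{k+1}\longrightarrow X.
\]
The group $\R$ of $k$-jets of automorphisms of $(\C^m,0)$ acts on it. If $\dim M=m$, let $F^k_r(M)\subset J^k(M)^r$ be the open set of $r$-tuples of jets of local isomorphisms with distinct base points. It is a principal $\R^r$-bundle over the space of $r$-tuples of distinct points of $M$.

\begin{df}
A {\em condition} of type $(k,r)$ on $N$ is a smooth, locally closed, $\R^r$-invariant subvariety $Z\subset J^k(N)^r$. A map $f:M\to N$ is {\em transverse to $Z$} if the morphism
\[
F^k_r(M)\to J^k(N)^r,\qquad (\gamma_1,\ldots,\gamma_r)\mapsto(f\circ\gamma_1,\ldots,f\circ\gamma_r)
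\]
is transverse to $Z$.
\end{df}

This is Mather's multijet transversality, phrased so that $Z$ does not depend on the source. If $f$ is transverse to $Z$, the $r$-tuples of distinct points at which its jets lie in $Z$ form a submanifold of the same codimension as $Z$. In particular, there are none if $\codim Z>rm$.

\begin{ex}\label{ex:conditions}
The following are conditions.
\begin{enumerate}
\item The $r$-tuples of $1$-jets with a common base point, of codimension $(r-1)n$.
\item The $1$-jets whose differential has $a$-dimensional kernel, of codimension $a(a+l)$. More generally, all Thom--Boardman strata.
\item The $1$-jets whose base point lies in a given smooth subvariety of $N$.
\end{enumerate}
\end{ex}

\subsection{Stable maps}
Let $f(x)=y$. Denote by $\theta_x$ the module of germs of vector fields on $M$ at $x$, by $\theta(f)_x$ the module of germs of vector fields along $f$, and by $tf:\theta_x\to\theta(f)_x$ the differential. Put
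\[
T^k_x(f)=\theta(f)_x\big/\big(tf(\theta_x)+(f^*\m_y+\m_x^{k+1})\,\theta(f)_x\big).
\]
For a finite set $S\subset f^{-1}(y)$, composing vector fields on $N$ with $f$ gives a linear map
\[
\omega^k_S:T_yN\longrightarrow\bigoplus_{x\in S}T^k_x(f).
\]
A multigerm is stable if all its unfoldings are trivial. We call $f$ {\em locally stable}, or simply {\em stable}, if all its multigerms $(M,S)\to(N,y)$ are stable.

\begin{thm}[{Mather \cite[\S1]{M4}; see also \cite[Ch.~3]{MNB}}]\label{thm:Mather}
If the multigerm $f:(M,S)\to(N,y)$ is stable, then $\omega_S^k$ is surjective for every $k$. Conversely, if $\omega^n_S$ is surjective, then the multigerm is stable.
\end{thm}

Let $J^k(m,n)$ be the vector space of $k$-jets $(\C^m,0)\to(\C^n,0)$. The contact group $\K$ acts on it as a connected algebraic group, and contains the right-left group of coordinate changes in the source and the target. The tangent space to the orbit of the jet of $f$ is
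\begin{equation}\label{eq:tangent}
tf(\m_x\theta_x)+f^*\m_y\,\theta(f)_x \mod \m_x^{k+1}\theta(f)_x .
\end{equation}
For smooth $\K$-invariant subvarieties $\eta_1,\ldots,\eta_r\subset J^k(m,n)$, let $Z(\eta_1,\ldots,\eta_r)$ consist of the $r$-tuples of jets in $N$ that have a common base point and whose $i$-th member lies in $\eta_i$ in local coordinates. It is a bundle over $N$ with fiber $\eta_1\times\cdots\times\eta_r$, and hence a condition.

\begin{lemma}[cf.\ \cite{M5}]\label{lem:contact}
Let $S=\{x_1,\ldots,x_r\}\subset f^{-1}(y)$, and let $\eta_i$ be the contact orbit of the $k$-jet of $f$ at $x_i$. Then $f$ is transverse to $Z(\eta_1,\ldots,\eta_r)$ at $(x_1,\ldots,x_r)$ if and only if $\omega^k_S$ is surjective.
\end{lemma}
\begin{proof}
The tangent space of $J^k(N)^r$ is $\bigoplus_i\theta(f)_{x_i}/\m_{x_i}^{k+1}\theta(f)_{x_i}$. The tangent space of $F^k_r(M)$ maps onto the image of $\bigoplus_i tf(\theta_{x_i})$. The tangent space of the condition is the sum of the $r$ spaces \eqref{eq:tangent} and a diagonal copy of $T_yN$. The quotient by these two subspaces is the cokernel of $\omega^k_S$.
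\end{proof}

\subsection{Nice dimensions}\label{s:nice}
\begin{df}[\cite{M5}]\label{df:nice}
The pair $(m,n)$ is {\em nice} if for every $k$ there is a closed $\K$-invariant subset $\Pi^k\subset J^k(m,n)$ of codimension greater than $m$ whose complement consists of finitely many orbits.
\end{df}

Mather determined the nice pairs \cite{M6}. For $l=1,2,3$ they are given by $m\le 6l+8$, and for $l\ge4$ by $m\le 6l+7$. In this range, every stable multigerm is right-left equivalent to a trivial unfolding of one of finitely many {\em prototypes}, indexed by the Mather multisingularities; see \cite[Sect.~2.4--2.6]{KR}.

\section{Characteristic classes}

\subsection{Algebraic cobordism}
The group $\Omega_m(N)=\Omega^{n-m}(N)$ is generated by the classes $[f]$ of maps $f:M^m\to N$, and disjoint union corresponds to addition. We use the following facts from \cite{LM}.

\begin{pro}\label{pro:Omega}
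The rings $\Omega^*(Y)$ of manifolds $Y$ have pullbacks and projective pushforwards, related by the projection formula, and $[f]=f_*1$. Moreover:
\begin{enumerate}
\item $\Omega^i(Y)=0$ for $i>\dim Y$.
\item Vector bundles have Chern classes, satisfying the Whitney formula and the splitting principle. For line bundles, $c_1(A\otimes A')=F(c_1(A),c_1(A'))$, where $F$ is the universal formal group law. Its coefficient ring $\LL$ is torsion free.
\item If a section of a bundle $U$ of rank $e$ is transverse to the zero section and has zero locus $W$, then $[W\hookrightarrow Y]=c_e(U)$.
\item The assignment $[f]\mapsto f_*[M]$ is a surjective homomorphism $\Omega_m(N)\to\CH_m(N)$. If $N$ is projective, taking the complex bordism class is a homomorphism $\Omega_m(N)\to MU_{2m}(N)$.
\end{enumerate}
\end{pro}

Put $c(f)=f^*c(TN)/c(TM)$. For a partition $\lambda$, the Landweber--Novikov class is
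\[
s_\lambda(f)=f_*\prod_i c_{\lambda_i}(f)\in H^*(N;\QQ).
\]
If $N$ is projective, then by (4) these classes, and all Chern numbers of $TM$ and $f^*TN$, are additive functions of $[f]$.

\subsection{Twisting a top Chern class}
\begin{lemma}\label{lem:twist}
Let $V$ be a vector bundle of rank $e$ and $A$ a line bundle on a manifold $Y$. For $d>\dim Y$ we have
\[
c_e(V)=\sum_{t=1}^d(-1)^{t-1}\binom dt\,c_e(V\otimes A^{t})\in\Omega^e(Y).
\]
\end{lemma}
\begin{proof}
Write $[t]x$ for the $t$-fold sum of $x$ under $F$. In $\LL[[v_1,\ldots,v_e,x]]$ set
\[
G_t=\prod_{i=1}^eF(v_i,[t]x),\qquad G=\sum_{t=0}^d(-1)^t\binom dt G_t.
\]
Over $\LL\otimes\QQ$ we have $F(v,[t]x)=\exp_F(\log_Fv+t\log_Fx)$. Hence
\[
G_t=\sum_{j\ge0} g_j(v_1,\ldots,v_e)\,t^j(\log_Fx)^j
\]
with $g_j$ independent of $t$. Since $\sum_t(-1)^t\binom dt t^j=0$ for $j<d$, the series $G$ is divisible by $x^d$ over $\LL\otimes\QQ$, and therefore over $\LL$. Substitute the Chern roots of $V$ for the $v_i$ and $c_1(A)$ for $x$. The result is zero, because $c_1(A)^d=0$.
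\end{proof}

\section{Transversality}\label{s:T}
Section~\ref{s:Tstatement} states the theorem and the two propositions behind it. The proofs follow in Sections~\ref{s:Bertini}--\ref{s:Tproof}.

\subsection{The Transversality Theorem}\label{s:Tstatement}
\begin{thm}[Transversality Theorem]\label{thm:T}
Let $N$ be a manifold, let $m\ge0$, and fix finitely many conditions on $N$. Every class in $\Omega_m(N)$ can be written as $[f_+]-[f_-]$, where the map
\[
f_+\sqcup f_-:M_+\sqcup M_-\to N
\]
is transverse to all the conditions.
\end{thm}

Until the proof of the theorem itself, we assume that $N$ is projective. Put $e=(m+1)(n+1)$.

\begin{df}
A vector bundle $U$ on $Y$ is {\em $(k,r)$-spanned} if
\[
H^0(Y,U)\to\bigoplus_{y\in S}U_y/\m_y^{k+1}U_y
\]
is surjective for every set $S$ of at most $r$ points. A {\em $(k,r)$-mobile triple} $(Y,p,U)$ consists of
\begin{itemize}
\item a projective manifold $Y$ of dimension $m+e$,
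\item a morphism $p:Y\to N$ with $\codim\Crit(p)>m$,
\item a $(k,r)$-spanned bundle $U$ of rank $e$ on $Y$.
\end{itemize}
We call $p_*c_e(U)\in\Omega_m(N)$ a {\em $(k,r)$-mobile class}.
\end{df}

A disjoint union of $(k,r)$-mobile triples is again one, so the $(k,r)$-mobile classes are closed under addition. A $(k,r)$-mobile triple is also $(k',r')$-mobile for $k'\le k$ and $r'\le r$.

\begin{pro}\label{pro:Bertini}
Let $(Y,p,U)$ be a $(k,r)$-mobile triple and $Z$ a condition of type $(k,r)$. For $s$ in a dense Zariski open subset of $H^0(Y,U)$, the zero locus $W_s$ is an $m$-dimensional manifold, the map $p|_{W_s}$ is transverse to $Z$, and $[p|_{W_s}]=p_*c_e(U)$.
\end{pro}

\begin{pro}\label{pro:mobile}
For all $k$ and $r$, every class in $\Omega_m(N)$ is a difference of two $(k,r)$-mobile classes.
\end{pro}

\subsection{Proof of Proposition \ref{pro:Bertini}}\label{s:Bertini}
Put $\Gamma=H^0(Y,U)$ and $Y^\circ=Y\setminus\Crit(p)$. The bundle $U$ is globally generated, and $\dim\Crit(p)<e$. By Bertini's theorem, the sections that are transverse to the zero section and have no zero on $\Crit(p)$ form a dense open set $\Gamma^\circ\subset\Gamma$. For $s\in\Gamma^\circ$, the formula for $[p|_{W_s}]$ follows from Proposition~\ref{pro:Omega}(3).

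Let $I\subset J^k(Y^\circ)^r$ be the open set of tuples $\gamma=(\gamma_1,\ldots,\gamma_r)$ of jets of immersions with distinct base points. Define
\[
P=\{(s,\gamma)\in\Gamma^\circ\times I:\ \gamma_i^*s=0\text{ for all }i\}.
\]
Each $\gamma_i$ is a closed embedding into the $k$-th infinitesimal neighborhood of its base point. As $U$ is $(k,r)$-spanned, the evaluation $\Gamma\to\bigoplus_iH^0(\gamma_i^*U)$ is surjective for every $\gamma\in I$. Its kernels form a vector bundle over $I$, and $P$ is open in this bundle. Thus $P$ is smooth and $P\to I$ is a submersion.

On $Y^\circ$ the morphism $p$ is locally a linear projection, so $J^k(Y^\circ)\to J^k(N)$ is a submersion too. Therefore
\[
\Phi:P\to J^k(N)^r,\qquad (s,\gamma)\mapsto(p\circ\gamma_1,\ldots,p\circ\gamma_r)
\]
is a submersion, and $Q=\Phi^{-1}(Z)$ is smooth.

The equation $\gamma_i^*s=0$ says that $\gamma_i$ factors through $W_s$. Hence the scheme-theoretic fiber $P_s$ of $P\to\Gamma^\circ$ is $F^k_r(W_s)$, and we must show that $\Phi|_{P_s}$ is transverse to $Z$ for general $s$. By generic smoothness, a general $s$ is a regular value of $Q\to\Gamma^\circ$. At a point $q\in Q\cap P_s$ we then have $T_qP=T_qQ+T_qP_s$. The differential of $\Phi$ maps $T_qP$ onto the normal space of $Z$, and maps $T_qQ$ to zero there. So it maps $T_qP_s$ onto the normal space. \qed

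\subsection{Shrinking the critical locus}\label{s:tower}
The next lemma is the main geometric step.

\begin{lemma}\label{lem:step}
Let $p:Y\to N$ be a morphism of projective manifolds. There exist a smooth projective morphism $\pi:Y'\to Y$ of relative dimension $n+1$, a section $\delta:Y\to Y'$ of $\pi$, a morphism $p':Y'\to N$ and a vector bundle $\Theta$ of rank $n+1$ on $Y'$ such that
\begin{enumerate}
\item $p'\circ\delta=p$,
\item $\delta_*1=c_{n+1}(\Theta)$ in $\Omega^{n+1}(Y')$,
\item $\codim\Crit(p')\ge\codim\Crit(p)+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be the blow-up of $N\times N\times\PP^1$ along $\Delta\times\{0\}$, where $\Delta$ is the diagonal, and let $b_1,b_2:B\to N$ be the two projections. {\em Both are submersions.} This is clear away from the exceptional divisor. Near the center, take local coordinates $(x,y,t)$ and change them to $(x,y-x,t)$ for $b_1$, or to $(y,y-x,t)$ for $b_2$. In either case $B$ becomes an open subset of $\C^n\times\operatorname{Bl}_0\C^{n+1}$, and the morphism becomes the first projection.

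The exceptional divisor $E\subset B$ is the bundle $\PP(TN\oplus\OO)$ of lines in the normal bundle of the center. Both $b_1$ and $b_2$ restrict on $E$ to the bundle projection. Form the fiber product of $p$ and $b_1$,
\[
Y'=Y\times_NB,\qquad \pi:Y'\to Y,\qquad q:Y'\to B,
\]
and put $p'=b_2\circ q$. The morphism $\pi$ is a base change of $b_1$, so it is smooth and projective of relative dimension $n+1$. The divisor $E'=q^{-1}(E)$ is the projective bundle $\PP(p^*TN\oplus\OO)$ over $Y$. Let $\delta$ be its section given by the line $0\oplus\OO$. Since $b_1=b_2$ on $E$, property (1) holds.

For (2), put $\Theta_0=\pi^*p^*TN\otimes\OO(-E')$ and $\Theta=\OO(E')\oplus\Theta_0$. The restriction $\OO(E')|_{E'}$ is the tautological line in $\pi^*p^*TN\oplus\OO$. Its projection to the first summand is a section of $\Theta_0|_{E'}$ that vanishes transversally along $\delta(Y)$ and nowhere else. Let $i:E'\to Y'$ be the inclusion. Proposition~\ref{pro:Omega}(3) and the projection formula give
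\[
\delta_*1=i_*i^*c_n(\Theta_0)=c_1(\OO(E'))\,c_n(\Theta_0)=c_{n+1}(\Theta).
\]

For (3), we have two reasons for $p'$ to be a submersion at a point $y'$. First, $Y'\setminus E'$ is an open subset of $Y\times N\times\PP^1$ on which $p'$ is the projection to $N$. Second, if $p$ is a submersion at $\pi(y')$, then its base change $q$ is a submersion at $y'$, and so is $b_2\circ q$. Consequently
\[
\Crit(p')\subset E'\cap\pi^{-1}(\Crit(p)).
\]
As $E'$ is a divisor in $Y'$ and a projective bundle over $Y$, the right-hand side has codimension $\codim\Crit(p)+1$.
\end{proof}

\begin{pro}\label{pro:tower}
Let $f:M\to N$ be a map and $j\ge0$. There exist a projective manifold $Y$ of dimension $m+j(n+1)$, an embedding $\iota:M\to Y$, a morphism $p:Y\to N$ and a bundle $V$ of rank $j(n+1)$ on $Y$ such that
\[
p\circ\iota=f,\qquad \iota_*1=c_{\mathrm{top}}(V),\qquad\codim\Crit(p)\ge j.
\]
In particular, $[f]=p_*c_{\mathrm{top}}(V)$.
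\end{pro}
\begin{proof}
For $j=0$ take $Y=M$, $p=f$ and $V=0$. To pass from $j$ to $j+1$, apply Lemma~\ref{lem:step} and set $\iota'=\delta\circ\iota$ and $V'=\pi^*V\oplus\Theta$. Since $\pi\circ\delta$ is the identity,
\[
\iota'_*1=\delta_*\delta^*\pi^*c_{\mathrm{top}}(V)=\pi^*c_{\mathrm{top}}(V)\cdot\delta_*1=c_{\mathrm{top}}(V').
\]
The other two properties follow from (1) and (3).
\end{proof}

\begin{rem}
For $j\ge n$, all fibers of $p$ have dimension at most $\dim Y-n$, so $p$ is flat. Thus Proposition~\ref{pro:tower} also gives a short proof of \cite[Thm.~1.6]{KV} over $\C$: every cycle is a flat pushforward of Chern classes.
\end{rem}

\subsection{Proof of the Transversality Theorem}\label{s:Tproof}
\begin{lemma}\label{lem:spanned}
Let $V$ be a vector bundle and $A$ a very ample line bundle on a projective manifold. Then $V\otimes A^t$ is $(k,r)$-spanned for all large $t$.
\end{lemma}
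\begin{proof}
Given distinct points $y_1,\ldots,y_r$, choose for $i\ge2$ a section $a_i$ of $A$ that vanishes at $y_i$ and not at $y_1$. Multiplying $\prod_{i\ge2}a_i^{k+1}$ by sections of $A^k$ realizes every $k$-jet at $y_1$, with zero $k$-jets at the other points. So $A^{r(k+1)-1}$ is $(k,r)$-spanned. Its tensor product with a globally generated bundle is then $(k,r)$-spanned, and all large twists of $V$ are globally generated.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:mobile}]
Differences of mobile classes form a subgroup, so it is enough to treat a generator $[f]$. Take $Y$, $p$ and $V$ from Proposition~\ref{pro:tower} with $j=m+1$. Then $V$ has rank $e$, and $\dim Y=m+e=d-1$, where $d=(m+1)(n+2)$. By Lemma~\ref{lem:spanned}, a high power $A$ of a very ample line bundle makes $(Y,p,V\otimes A^t)$ a $(k,r)$-mobile triple for every $t\ge1$. Lemma~\ref{lem:twist} gives
\[
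[f]=p_*c_e(V)=\sum_{t=1}^d(-1)^{t-1}\binom dt\,p_*c_e(V\otimes A^t).
\]
Now collect the terms with $t$ odd and those with $t$ even.
\end{proof}

Together with Proposition~\ref{pro:Bertini}, the last display is formula~\eqref{eq:main}.

\begin{proof}[Proof of Theorem~\ref{thm:T}]
Suppose first that $N$ is projective, and let $(k,r)$ bound the types of the conditions. By Proposition~\ref{pro:mobile}, the given class is the difference of the classes of two $(k,r)$-mobile triples. Apply Proposition~\ref{pro:Bertini} to the disjoint union of these triples, once for each condition. A section in the intersection of the resulting open sets gives $f_+\sqcup f_-$.

In general, embed $N$ as a dense open subset of a projective manifold $\overline N$. Conditions on $N$ are also conditions on $\overline N$. By resolution of singularities, every map to $N$ is the restriction over $N$ of a map to $\overline N$, so $\Omega_m(\overline N)\to\Omega_m(N)$ is surjective. Apply the projective case and restrict the resulting maps over $N$.
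\end{proof}

\section{Stability}\label{s:S}

\subsection{The Stability Theorem}
\begin{thm}[Stability Theorem]\label{thm:S}
Let $N$ be any projective manifold of dimension $n$, and let $m\ge1$. The following are equivalent.
\begin{enumerate}
\item The pair $(m,n)$ is nice.
\item Every class in $\Omega_m(N)$ equals $[f_+]-[f_-]$, where $f_+\sqcup f_-$ is stable.
\item The classes of stable maps span $\Omega_m(N)\otimes\QQ$.
\end{enumerate}
The implication $(1)\Rightarrow(2)$ holds for quasi-projective $N$ as well.
\end{thm}

The implication $(2)\Rightarrow(3)$ is clear. We prove the other two in turn.

\subsection{Proof in the nice dimensions}
The implication $(1)\Rightarrow(2)$ follows from the Transversality Theorem and the next lemma, which is Mather's argument.

\begin{lemma}\label{lem:finite}
If $(m,n)$ is nice, there are finitely many conditions on $N$ such that every map transverse to them is stable.
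\end{lemma}
\begin{proof}
Take $k=n$ in Definition~\ref{df:nice}. Using iterated singular loci, partition $\Pi^n$ into finitely many smooth $\K$-invariant pieces. Our conditions are $Z(\zeta)$ for each piece $\zeta$, and $Z(\eta_1,\ldots,\eta_r)$ for $r\le n+1$ and all orbits $\eta_i$ outside $\Pi^n$.

Let $f$ be transverse to them. Since $\codim\Pi^n>m$, no jet of $f$ lies in $\Pi^n$. By Lemma~\ref{lem:contact}, $\omega^n_S$ is surjective for every set $S$ of at most $n+1$ points of a fiber. As $\dim T_yN=n$, a fiber then contains at most $n$ points $x$ with $T^n_x(f)\ne0$. The other points contribute nothing to the target of $\omega^n_S$. Hence $\omega^n_S$ is surjective for every finite $S$, and $f$ is stable by Theorem~\ref{thm:Mather}.
\end{proof}

\subsection{Proof outside the nice dimensions}\label{s:converse}
\begin{lemma}\label{lem:unstable}
If $(m,n)$ is not nice, then for some $k$ there is an irreducible, closed, right-left invariant subvariety $\Sigma\subset J^{k+1}(m,n)$ of codimension at most $m$ that contains no jet of a stable germ.
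\end{lemma}
\begin{proof}
Choose $k$ for which no $\Pi^k$ exists, and put $J=J^k(m,n)$. By Rosenlicht's theorem \cite{Ro}, an irreducible $\K$-variety has either a dense orbit or a nonconstant invariant rational function. By Noetherian induction we can therefore partition $J$ into finitely many smooth, irreducible, invariant pieces with two properties. The linear part of the jet has constant rank on each piece. Each piece either is an orbit or carries an invariant regular function with nowhere vanishing differential.

If all pieces of the second kind had codimension greater than $m$, the closure of their union would serve as $\Pi^k$. So there is such a piece $\zeta$, with function $\varphi$, of codimension $c\le m$. Let $a$ and $b$ be the dimensions of the kernel and the cokernel of the linear part on $\zeta$. The jets of maximal rank form a single orbit, so $a,b\ge1$. Hence $c\ge ab\ge a$.

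For a $(k+1)$-jet $h$ with truncation $z\in J$, let $\partial_h:\C^m\to J$ send the $i$-th basis vector to the $k$-jet of $\partial h/\partial x_i$ with its constant term removed. By \eqref{eq:tangent}, the cokernel of $\omega^k_{\{0\}}$ for a germ with jet $h$ is
\[
J\big/\big(T_z(\K z)+\im\partial_h\big).
\]
Let $\Sigma'\subset J^{k+1}(m,n)$ be the set where this cokernel is nonzero. It is closed, being given by a rank condition, and it is right-left invariant. By Theorem~\ref{thm:Mather} it contains no jet of a stable germ. The right-left group is connected, so the components of $\Sigma'$ are invariant. It remains to show that $\codim\Sigma'\le m$.

Let $\tilde\zeta\subset J^{k+1}(m,n)$ be the preimage of $\zeta$. Over it, consider the map of vector bundles
\[
\bar\partial_h:\C^m\longrightarrow J\big/\ker\big(d_z\varphi:T_z\zeta\to\C\big),
\]
whose target has rank $c+1$. The kernel of $d_z\varphi$ contains $T_z(\K z)$. So the locus $D\subset\tilde\zeta$ where $\bar\partial_h$ is not surjective lies in $\Sigma'$.

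This locus is not empty. Indeed, a jet in $\zeta$ is right-left equivalent to one of the form $(u,v)\mapsto(u,g(u,v))$ with $v\in\C^a$. Subtracting multiples of the components $u_i$ shows that it is contact equivalent to $(u,v)\mapsto(u,g(0,v))$. The $(k+1)$-jet $h$ of this polynomial germ lies in $\tilde\zeta$, and its derivatives in the $u$-directions are constant. Thus $\bar\partial_h$ has rank at most $a\le c$.

A nonempty locus where a $(c+1)\times m$ matrix has rank at most $c$ has codimension at most $m-c$. Hence $\codim\Sigma'\le c+(m-c)=m$.
\end{proof}

We use the following positivity theorem.

\begin{thm}[{Fulton--Lazarsfeld \cite[Thm.~II]{FL}}]\label{thm:FL}
Let $H$ be an ample vector bundle on a projective variety, and let $C\subset H$ be a nonempty closed cone of pure dimension equal to the rank of $H$. Then the intersection number of $C$ with the zero section is positive.
\end{thm}

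\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem~\ref{thm:S}]
Suppose that $(m,n)$ is not nice. Take $\Sigma$ from Lemma~\ref{lem:unstable}, and let $c\le m$ now denote its codimension. For a map $f:M\to N$, consider the bundle over $M$ whose fiber at $x$ consists of the $(k+1)$-jets $(M,x)\to(N,f(x))$. It has a subbundle with fiber $\Sigma$, and a section given by the jets of $f$. The pullback of the class of the subbundle along this section is the classical Thom polynomial $\operatorname{Tp}_\Sigma(f)\in H^{2c}(M;\ZZ)$. It is a universal polynomial in the Chern classes of $TM$ and $f^*TN$; see \cite[Sect.~2.1.1]{Oh}. Thus
\begin{equation}\label{eq:I}
\mathcal I(f)=\int_M\operatorname{Tp}_\Sigma(f)\cdot c_1(T^*M)^{m-c}
\end{equation}
is a Chern number, and defines a homomorphism $\Omega_m(N)\to\ZZ$. It vanishes on stable maps, because their jets miss $\Sigma$. We show that it is not identically zero.

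Let $M$ be a projective $m$-fold with ample cotangent bundle, for instance a smooth compact ball quotient \cite[Sect.~6.3.B]{La}, and let $f$ be constant. A chart at the image point identifies the jet bundle with the vector bundle $H$ with fibers $(\m_x/\m_x^{k+2})\otimes\C^n$, and the jets of $f$ with its zero section. The bundle $H$ is an iterated extension of the ample bundles $\operatorname{Sym}^iT^*M\otimes\C^n$, $1\le i\le k+1$, so it is ample. The subbundle with fiber $\Sigma$ is a cone, since the right-left group contains the dilations of the target.

Let $X\subset M$ be the intersection of $m-c$ general divisors in a very ample multiple of the canonical class. Over $X$, the cone has dimension equal to the rank of $H$. By Theorem~\ref{thm:FL}, $\int_X\operatorname{Tp}_\Sigma(f)>0$. Hence $\mathcal I(f)>0$, and $[f]$ is not in the rational span of the stable maps.
\end{proof}

\section{Application to algebraic cycles}

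\begin{thm}\label{thm:cycles}
Let $N$ be a manifold and $m<n$. Every class in $\CH_m(N)$ equals $[X_+]-[X_-]$, where $X_+$ and $X_-$ are reduced closed subvarieties of pure dimension $m$ without common components, and $X=X_+\cup X_-$ has the following properties.
\begin{enumerate}
\item The normalization $\nu:M\to X$ has smooth source.
\item The points of $X$ with at least $r$ preimages form a set of dimension at most $n-rl$. The points of $M$ where $d\nu$ has $a$-dimensional kernel form a set of codimension at least $a(a+l)$.
\item $\dim\Sing X\le 2m-n$.
\item If $(m,n)$ is nice, then $M\to N$ is stable. Thus, near each point of $X$, the pair $(N,X)$ is biholomorphic to the target and the image of a trivial unfolding of the prototype of a Mather multisingularity.
\end{enumerate}
In addition, $M\to N$ can be taken transverse to any finite set of conditions.
\end{thm}
\begin{proof}
Lift the class to $\Omega_m(N)$ by Proposition~\ref{pro:Omega}(4), and apply the Transversality Theorem. Use the given conditions, those of Example~\ref{ex:conditions}(1) for $r\le n+1$, the rank conditions of Example~\ref{ex:conditions}(2), and, in the nice case, those of Lemma~\ref{lem:finite}. Let $f=f_+\sqcup f_-:M\to N$ be the resulting map, and let $X_\pm$ be the image of $f_\pm$.

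For $r\le n+1$, the $r$-tuples of distinct points with a common image form a set of dimension at most $rm-(r-1)n=n-rl$. For $r=n+1$ this set is empty, so $f$ is finite. For $r=2$ its dimension is less than $m$, so $f$ is birational onto $X$, and distinct components have distinct images. Hence $f$ is the normalization of $X$, and $f_{\pm*}[M_\pm]=[X_\pm]$. With the rank conditions, this proves (1) and (2).

The variety $X$ is smooth at any point that has a single preimage at which $f$ is an immersion. By (2), the other points form a set of dimension at most $\max(n-2l,\,m-l-1)=2m-n$. This proves (3). Part (4) follows from Lemma~\ref{lem:finite} and Section~\ref{s:nice}.
\end{proof}

\begin{ex}
For $3m<2n$, transverse crossings of two sheets and generalized Whitney umbrellas suffice. For $m=4$ and $n=6$, the variety $X$ has at worst a surface of double points, a curve of umbrellas, and finitely many ordinary triple points.
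\end{ex}

\begin{rem}
For $2m<n$ the variety $X$ is smooth, and by Example~\ref{ex:conditions}(3) it can be taken transverse to finitely many given smooth subvarieties of $N$. This is the integral form of Kleiman's strong smoothability \cite{Kl1}, which is left open at the end of the introduction of \cite{KV}.
\end{rem}

\section{Application to universal formulas}

Let $N$ be projective. A {\em constraint} is a pair $(P,\Lambda)$, where $P$ is a polynomial in the variables $s_\lambda$ with coefficients in $H^*(N;\QQ)$, and $\Lambda\subset H^*(N;\QQ)$ is a subgroup. A map $f$ satisfies it if $P(s_\lambda(f))\in\Lambda$. The choice $\Lambda=0$ gives identities, and the lattice of integral classes gives congruences.

\begin{thm}\label{thm:constraints}
Let $N$ be projective and $m\ge1$. The pair $(m,n)$ is nice if and only if every constraint satisfied by all stable maps from $m$-folds to $N$ is satisfied by all maps from $m$-folds to $N$.
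\end{thm}
\begin{proof}
Suppose that $(m,n)$ is nice and that all stable maps satisfy $(P,\Lambda)$. Given $f$, write $[f]=\beta_+-\beta_-$ with $(n,n+1)$-mobile classes $\beta_\pm$. For positive integers $a$ and $b$, the class $a\beta_++b\beta_-$ is mobile. By Proposition~\ref{pro:Bertini} and the proof of Lemma~\ref{lem:finite}, it is the class of a stable map. Since the $s_\lambda$ are additive,
\[
(a,b)\mapsto P\big(s_\lambda(a\beta_++b\beta_-)\big)
\]
is a polynomial function on $\ZZ^2$, and its values at positive integers lie in $\Lambda$. By finite differences in each variable, its value at $(1,-1)$ is an integer combination of those values. So $f$ satisfies the constraint.

Suppose that $(m,n)$ is not nice. Since $c(TM)=f^*c(TN)/c(f)$, the pushforward to $N$ of the integrand in \eqref{eq:I} is linear in the $s_\lambda(f)$, with coefficients in $H^*(N;\QQ)$. By Section~\ref{s:converse}, it vanishes for all stable maps but not for all maps.
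\end{proof}

\begin{ex}
Let $l=1$ and $n\le15$. For a stable map $g$, Koncki and Rim\'anyi show that
\[
\exp(S_\varnothing)(g)=\ssm(N\setminus\im g),
\]
where the Master Series $S_\varnothing=-s_\varnothing+\frac12s_1+\frac16(7s_2-2s_{11})+\cdots$ is linear in the $s_\lambda$ \cite[Sect.~8--9]{KR}. Let $f$ be an arbitrary map, not necessarily finite, and write $[f]=[f_+]-[f_-]$ as in the Stability Theorem. Then
\[
\exp(S_\varnothing)(f)=\frac{\ssm(N\setminus\im f_+)}{\ssm(N\setminus\im f_-)}.
\]
In particular, this class is integral.
\end{ex}

\begin{cor}
If $(m,n)$ is nice, every continuous map from a closed stably complex $2m$-manifold to $\C\PP^n$ is bordant to a difference of two stable algebraic maps.
\end{cor}
\begin{proof}
The $MU_*$-module $MU_*(\C\PP^n)$ is generated by linear subspaces, and $MU_*$ is generated by projective manifolds by Milnor's theorem. So $\Omega_m(\PP^n)\to MU_{2m}(\C\PP^n)$ is surjective, and the Stability Theorem applies.
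\end{proof}

\section{Application to real algebraic maps}\label{s:real}

On real loci the construction gives density in the usual sense, with genericity at all {\em complex} points.

\begin{thm}\label{thm:real}
Let $f:M\to N$ be a morphism of smooth projective varieties over $\RR$, and fix finitely many conditions on $N_\C$. Then $f:M(\RR)\to N(\RR)$ is a $C^\infty$-limit of maps $g\circ\phi$, where $g:W\to N$ is a morphism from a smooth projective $m$-fold over $\RR$, $\phi:M(\RR)\to W(\RR)$ is a diffeomorphism, and $g_\C$ is transverse to the conditions. If $(m,n)$ is nice, $g_\C$ can be taken stable.
\end{thm}
\begin{proof}
The data $Y,\iota,p,V$ of Proposition~\ref{pro:tower}, for $j=m+1$, are defined over $\RR$. We claim that $V$ has a real $C^\infty$ section $\sigma$ over $Y(\RR)$ that is transverse to the zero section and has zero set $M(\RR)$. In Lemma~\ref{lem:step}, extend the section of $\Theta_0$ on $E'(\RR)$ to a $C^\infty$ section on $Y'(\RR)$, and pair it with the canonical section of $\OO(E')$. The resulting section of $\Theta$ cuts out $\delta(Y(\RR))$ transversally. Pairing it with the pullback of the section from the previous step proves the claim by induction.

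Embed $Y$ in a real projective space, let $A=\OO(1)$, and let $\rho$ be the sum of the squares of the coordinates. For large $t_0$, the bundle $V\otimes A^{2t_0}$ is generated by real algebraic sections, so $\rho^{t_0}\sigma$ is a combination of them with $C^\infty$ coefficients. By the Weierstrass theorem, these coefficients are $C^\infty$-limits of quotients $G/\rho^i$, with $G$ a real form of degree $2i$. Hence $\sigma$ is a $C^\infty$-limit of sections $s/\rho^t$, with $s$ a real section of $V\otimes A^{2t}$.

Multiplying $s$ by a power of $\rho$, we may assume by Lemma~\ref{lem:spanned} that $(Y_\C,p,V\otimes A^{2t})$ is mobile for the types of the given conditions. Real points are dense, in the Euclidean topology on real sections, in any dense Zariski open set of sections. So after an arbitrarily small real perturbation, $s$ satisfies Proposition~\ref{pro:Bertini} for each condition. Put $W=W_s$ and $g=p|_W$. As $s/\rho^t$ is close to the transverse section $\sigma$ on the compact manifold $Y(\RR)$, its zero set $W(\RR)$ is the image of an embedding $\phi$ close to $\iota$. Then $g\circ\phi$ is close to $p\circ\iota=f$. The last assertion follows from Lemma~\ref{lem:finite}.
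\end{proof}

\begin{rem}
By the relative Nash--Tognoli theorem \cite[Prop.~4.1]{BT}, a $C^\infty$ map from a closed manifold to $N(\RR)$ whose unoriented bordism class is algebraic is a limit of real loci of morphisms $f$ as above. So Theorem~\ref{thm:real} applies to all such maps. For $2m<n$ it recovers Benoist's approximation theorem for submanifolds \cite[Thm.~0.6]{Be}.
\end{rem}

\end{document}
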